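\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand\bF{{\mathbb F}}
\newcommand\bL{{\mathbb L}}
\newcommand\bP{{\mathbb P}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cO{{\mathcal O}}
\newcommand\id{{\rm id}}
\newcommand\pr{{\rm pr}}
\newcommand\Alb{{\rm Alb}}
\newcommand\Aut{{\rm Aut}}
\newcommand\Bir{{\rm Bir}}
\newcommand\End{{\rm End}}
\newcommand\Gal{{\rm Gal}}
\newcommand\Hom{{\rm Hom}}
\newcommand\Pic{{\rm Pic}}
\newcommand\Var{{\rm Var}}
\newcommand\rat{\dashrightarrow}

\title{Cancellation and unique factorization\\ in birational geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

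\begin{abstract}
Let $X$, $Y$, $Z$ be varieties over an algebraically closed field of any
characteristic, such that $X \times Z$ is birational to $Y \times Z$.
We show that $X$ is birational to $Y$, unless $X$ and $Z$ are both
uniruled, or their maximal non-uniruled quotients carry non-trivial
birational actions of the same simple abelian variety. A non-uniruled
variety can be cancelled from all products if and only if no abelian variety
acts non-trivially on a model of it. Moreover, non-uniruled varieties factor
uniquely into primes, up to birational equivalence and abelian varieties.
\end{abstract}

\section{Introduction and statement of the main results}
\label{sec:int}

Let $X$, $Y$, $Z$ be varieties over an algebraically closed field $k$, and
denote birational equivalence by $\sim$. The \emph{birational cancellation
problem} asks when
\[ X \times Z \sim Y \times Z \quad \text{implies} \quad X \sim Y. \]
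For $Z = \bP^n$, the question goes back to Zariski. In that case the
implication holds if $X$ is not uniruled; see \cite{Nagata, Deveney} for
results of this type, \cite[Lem.~A.4]{LS} for a version where $Z$ is
separably rationally connected, and \cite{Kang, BY} for low dimensions. The
reason is that $X$ can be recovered from $X \times \bP^n$ by contracting
rational curves. No such procedure is available for an arbitrary $Z$,
which may be equal to $X$.

There are two classical kinds of counterexamples. Beauville,
Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer found a non-rational complex
threefold $V$ with $V \times \bP^3 \sim \bP^3 \times \bP^3$
(see \cite{BCSS}), and Shioda showed that cancellation fails for
elliptic curves (see \cite{Shioda}). We will see that uniruledness and
abelian varieties account for every failure of cancellation, in all
dimensions and characteristics.

The function field of any variety $X$ has a largest non-uniruled subfield,
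say $k(N(X))$. Also, there is a largest abelian variety acting faithfully
on a birational model of $N(X)$; we denote it by $A(X)$. For example,
$A(X) = 0$ if $X$ has trivial Albanese variety, or if $X$ is of general type
and $k$ has characteristic $0$.

\begin{mainthm}\label{thm:cancel}
Assume that $X \times Z \sim Y \times Z$, and that at least one of $X$, $Z$
is not uniruled.
\begin{enumerate}
\item[{\rm (i)}] There is an abelian variety $B$ such that
$X \times B \sim Y \times B$.
\item[{\rm (ii)}] If $\Hom(A(X),A(Z)) = 0$, then $X \sim Y$.
\end{enumerate}
\end{mainthm}

We say that $Z$ is \emph{cancellable} if $X \times Z \sim Y \times Z$
implies $X \sim Y$ for all varieties $X$, $Y$.

\begin{mainthm}\label{thm:crit}
A non-uniruled variety $Z$ is cancellable if and only if $A(Z) = 0$.
\end{mainthm}

Write $X \approx Y$ if $X \times B \sim Y \times B'$ for some abelian
varieties $B$, $B'$. A non-uniruled variety $Z$ is \emph{prime} if it is not
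birational to an abelian variety, and if $Z \approx Z_1 \times Z_2$ forces
$Z_1$ or $Z_2$ to be birational to an abelian variety (possibly a point).
A variety is \emph{indecomposable} if it has positive dimension and is not
birational to a product of two varieties of positive dimension.

\begin{mainthm}\label{thm:factor}
Let $X$ be a non-uniruled variety.
\begin{enumerate}
\item[{\rm (i)}] We have $X \approx Z_1 \times \cdots \times Z_r$ for prime
varieties $Z_i$, which are unique up to order and $\approx$.
\item[{\rm (ii)}] If $A(X) = 0$, then $X \sim Z_1 \times \cdots \times Z_r$
for indecomposable varieties $Z_i$, and the set of subfields
$k(Z_i) \subset k(X)$ is the same for all such decompositions.
\end{enumerate}
\end{mainthm}

Our conventions are fixed in \S \ref{subsec:nu}, and $A(X)$ is constructed
in \S \ref{subsec:ab}. The three theorems are proved in
\S \ref{subsec:cancel}, \S \ref{subsec:crit} and \S \ref{subsec:factor}.
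Both assertions of Theorem \ref{thm:cancel} can fail when $X$ and $Z$ are
uniruled (Remark \ref{rem:sharp}); we have no positive result in that case.

The closest earlier results that we know of concern isomorphisms. Fujita
proved that a projective factor $Z$ can be cancelled from a product of
complete varieties $X \times Z$, when the Albanese varieties of $X$ and $Z$
have no common isogeny factor (see \cite{Fujita}). The condition in
Theorem \ref{thm:cancel} (ii) is weaker, since $A(X)$ is isogenous to a
factor of $\Alb(X)$. Cancellation and unique decomposition were studied by
Horst for compact complex spaces, and by Hauser and M\"uller for analytic
germs (see \cite{Horst, HM}). Also, canonically polarized complex manifolds
decompose uniquely into irreducible factors, by a theorem of Bhatt, Ho,
Patakfalvi and Schnell (see \cite[Thm.~1.3]{BHPS}). In characteristic $0$,
product structures persist under certain birational maps (see
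\cite[Prop.~18]{KL} and \cite[Prop.~4.8]{Druel}); this links the biregular
and birational problems when minimal or canonical models are available.

Theorem \ref{thm:factor} has two immediate consequences for a non-uniruled
variety $X$. If $X^n \sim Y^n$ for some $n \geq 1$, then $X \approx Y$, and
even $X \sim Y$ when $A(X) = 0$. If $A(X) = 0$ and
$X \sim \prod_i Z_i^{n_i}$, where the $Z_i$ are indecomposable and pairwise
non-birational, then
$\Bir(X) \cong \prod_i \Bir(Z_i)^{n_i} \rtimes \mathfrak{S}_{n_i}$.
The next application extends a finiteness theorem of Lenstra, Oort and
Zarhin on abelian varieties (see \cite{LOZ}).

\begin{maincor}\label{cor:fin}
Let $X$ be a non-uniruled variety. The varieties $Y$ such that
$X \sim Y \times W$ for some $W$ form finitely many birational classes.
\end{maincor}

Our last application concerns the Grothendieck ring of varieties
$K_0(\Var_k)$; let $\bL$ be the class of the affine line. Poonen used abelian
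varieties to produce zero divisors in this ring (see \cite{Poonen}), and
algebraically independent families were constructed in \cite{Naumann, LiuS}.

\begin{maincor}\label{cor:ring}
Assume that $k$ has characteristic $0$. The class of a smooth projective
non-uniruled variety $Z$ is a zero divisor in $K_0(\Var_k)/(\bL)$ if and
only if $A(Z) \neq 0$. Moreover, smooth projective prime varieties which are
pairwise inequivalent under $\approx$ have algebraically independent
classes in $K_0(\Var_k)$.
\end{maincor}

The proofs use neither minimal models nor resolution of singularities. As
in the Krull--Schmidt theorem and its biregular analogues, we compare two
decompositions by composing their projections. This yields families of
rational self-maps which specialize to the identity. On a non-uniruled
variety, such maps are birational; this follows from a theorem of Abhyankar,
used in the manner of Matsusaka and Mumford (see \cite{MM}). They are in
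fact translations by an abelian variety. For families of birational maps in
characteristic $0$, this is due to Hanamura (see \cite{Hanamura}). We prove
it in any characteristic by means of the morphism to a Picard scheme
obtained by pulling back an ample line bundle along orbits, a technique used
for regular actions in \cite[\S 3.3]{Brion}.

\section{Preliminaries}
\label{sec:prel}

\subsection{Non-uniruled function fields}
\label{subsec:nu}

The ground field $k$ is algebraically closed, of arbitrary characteristic.
A \emph{variety} is a separated integral scheme of finite type over $k$,
and a \emph{model} of $X$ is a variety equipped with a birational map to $X$.
A \emph{function field} is a finitely generated extension of $k$; all
subfields are assumed to contain $k$. If $X \rat Q$ is dominant and the
extension $k(X)/k(Q)$ is regular, then the fibers over the $k$-points of a
dense open of $Q$ are varieties, called \emph{general fibers}. A birational
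map over $Q$ induces birational maps of general fibers.

We denote by $a : X \rat \Alb(X)$ the universal rational map to an abelian
variety. Its formation commutes with algebraically closed extensions of
$k$. Recall that a rational map to an abelian variety is defined at every
smooth point; if its source is a product, then it is a sum of rational maps
on the factors (see \cite[Chap.~II]{Lang}).

A variety $X$ is \emph{uniruled} if there is a dominant rational map
$W \times \bP^1 \rat X$ which does not factor through $W$; this map need not
be separable. For a function field $K$, we set
\[ K^{\flat} := \bigcap_{\iota} \iota^{-1}(F), \]
where $\iota : K \to F(t)$ runs over the $k$-embeddings into rational function
fields in one variable over extensions $F$ of $k$. Then $X$ is non-uniruled
if and only if $K := k(X)$ satisfies $K^{\flat} = K$; we then say that
$K$ is non-uniruled. It is clear from this description that non-uniruledness
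is preserved by composita, by finite extensions, and by algebraically
closed extensions of the ground field. Also, a product is non-uniruled if
and only if both factors are.

\begin{lemma}\label{lem:N}
The function field of a variety $X$ has a largest non-uniruled subfield,
$k(N(X))$. For any variety $Z$, we have
$k(N(X \times Z)) = k(N(X) \times N(Z))$.
\end{lemma}

\begin{proof}
Let $K := k(X)$. In the sequence
$K \supset K^{\flat} \supset K^{\flat\flat} \supset \cdots$, each field is
algebraically closed in the previous one. So the sequence stabilizes, and its
last term is non-uniruled. This term contains every non-uniruled subfield,
since $\flat$ preserves inclusions.

Let $L := k(Z)$. For any extension $E$ of $k$, denote by $EL$ the fraction
field of $E \otimes_k L$. Choose a transcendence basis $s$ of $L$ and a basis
$(b_i)$ of $L$ over $k(s)$. An element of $EL$ has a unique expression
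$\sum r_i b_i$ with $r_i \in E(s)$. Write the $r_i$ in lowest terms, with
denominators monic for some monomial order. Then the element lies in $E'L$,
for a subfield $E' \subset E$, if and only if all the coefficients lie in
$E'$. Thus, $E' \mapsto E'L$ commutes with intersections.

Now every $\iota : K \to F(t)$ extends to an embedding $KL \to (FL)(t)$,
under which the preimage of $FL$ is $\iota^{-1}(F)L$. Hence
$(KL)^{\flat} \subset K^{\flat}L$. By iteration, every non-uniruled subfield
of $KL$ lies in $k(N(X) \times Z)$. The same argument applied to the second
factor shows that it lies in $k(N(X) \times N(Z))$, which is non-uniruled.
\end{proof}

We will use the following theorem of Abhyankar: if a divisorial valuation of
the function field of a variety is centered at a regular point of codimension
at least $2$, then its residue field is of the form $F(t)$ (see
\cite[Prop.~3]{Abhyankar} or \cite[VI.1.2]{Kollar}).

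\begin{lemma}\label{lem:val}
Let $X$ be a variety, $T$ a smooth projective curve, and $v$ a divisorial
valuation of $k(T \times X)$ with non-uniruled residue field. Then the center
of $v$ on $T \times X'$ is a divisor, for all sufficiently high normal
projective models $X'$ of $X$. If $v$ is non-trivial on $k(T)$, then it is
the valuation $v_t$ along $\{t\} \times X$, where $t$ is its center on $T$.
\end{lemma}

\begin{proof}
The residue field of $v\vert_{k(X)}$ has transcendence degree at least
$\dim(X) - 1$. So this restriction is trivial or divisorial, and its center
on a sufficiently high normal projective model $X'$ has codimension at most
$1$. Then $T \times X'$ is regular at the center of $v$. By Abhyankar's
theorem, this center has codimension $1$. Both assertions follow.
\end{proof}

\subsection{Deformations of the identity}
\label{subsec:def}

Given a rational map $g : T \times X \rat X$, we write $g_t := g(t,-)$ and
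\[ G := (\pr_T, g) : T \times X \rat T \times X. \]
We say that $g$ is a \emph{deformation of the identity} if $T$ is a normal
variety with a point $0 \in T(k)$ such that $g$ is defined at the generic
point of $\{0\} \times X$, and $g_0 = \id$.

\begin{proposition}\label{prop:deg}
Let $g$ be a deformation of the identity of a non-uniruled variety $X$.
Then $G$ is birational, and $\pr_X \circ G^{-1}$ is a deformation of the
identity.
\end{proposition}

\begin{proof}
The map $G$ is quasi-finite at the generic point of $\{0\} \times X$. Hence it
is dominant, of some finite degree $m$. It suffices to show that $m = 1$,
since $G$ is then a local isomorphism at that point by Zariski's main
theorem.

As $G$ is finite and flat over a dense open, $g_t$ has degree $m$ for all $t$
in a dense open of $T$. Pulling back to the normalization of a curve which
contains $0$ and meets this open, we may assume that $T$ is a smooth
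projective curve. Let $w$ be a valuation of the function field of the
source of $G$, lying over the valuation $v_0$ of the target. Then $w$ is
divisorial and its residue field is finite over $k(X)$, hence non-uniruled.
So $w = v_0$ by Lemma \ref{lem:val}. The ramification index is $1$ since $G$
is a map over $T$, and the residue degree is $1$ since $g_0 = \id$. As
normalizations of varieties are finite, $m$ is the sum over all $w$ of the
products of these two numbers. Thus, $m = 1$.
\end{proof}

\begin{proposition}\label{prop:alb}
Let $X$ be a non-uniruled variety, $T$ a smooth projective curve, and
$g : T \times X \rat X$ a rational map such that $G$ is birational. If
$a(g(t,x)) = a(x) + c$ for some $c \in \Alb(X)(k)$, then $g_t$ is independent
of $t$.
\end{proposition}

\begin{proof}
We may take $X$ normal and projective, with generic point $\eta$ and function
field $K$. The generic fiber of $\pr_X$ is the curve $T_K$, and $G^{-1}$
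restricts to a dominant morphism over $T$,
\[ \gamma : T_K \longrightarrow T \times X. \]
Via $\gamma$, the closed points of $T_K$ define divisorial valuations of
$k(T \times X)$. Their residue fields are finite over $K$, hence
non-uniruled. All but finitely many of them are centered on divisors, since
$G$ is an isomorphism on a dense open. We apply Lemma \ref{lem:val} to the
others and replace $X$ with a higher model; this does not change $T_K$.
Now all points of $\gamma(T_K)$ have codimension at most $1$. So they lie in
$T \times U$, where $U$ is the smooth locus of $X$. Moreover, $g$ is defined
at these points and sends them to $\eta$.

Choose an effective ample divisor $D$ on $X$, and $t_0 \in T(k)$ such that
$g_{t_0}$ is dominant. Then $\Delta := g^*(D)$ is an effective divisor on the
smooth variety $T \times U$, which restricts to an effective divisor
$\Delta_0$ on $\{t_0\} \times U$. Let $h \geq 0$ be the degree of $\Delta$ on
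the fibers of $\pr_U$. The line bundle $\cO(\Delta)$ defines a morphism
$U \to \Pic^h_T$, which factors as $\lambda \circ a$ for a morphism
$\lambda : \Alb(X) \to \Pic^h_T$. Denote by $M$ the pull-back to
$T \times \Alb(X)$ of the Poincar\'e bundle, normalized to be trivial along
$t_0$. By the universal property of the Picard scheme,
\[ \cO(\Delta) \cong (\id_T \times a)^*(M) \otimes \pr_U^* \cO(\Delta_0). \]
We pull this back under $\gamma$ and take degrees over $K$. The left-hand
side gives $0$, as $\gamma(T_K)$ does not meet $\Delta$. By assumption,
$(\id_T \times a) \circ \gamma$ is the map $t \mapsto (t, a(\eta) - c)$; so the
first factor on the right gives $h$. The second factor gives a non-negative
number, as $\Delta_0$ is effective and $\gamma$ is dominant. Therefore
$h = 0$. Since $D$ is ample, the map $t \mapsto g(t,\eta)$ is constant.
\end{proof}

\subsection{The abelian variety $A(X)$}
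\label{subsec:ab}

An action is called \emph{faithful} if its scheme-theoretic kernel is trivial.

\begin{proposition}\label{prop:A}
Let $X$ be a non-uniruled variety. There is an abelian variety $A = A(X)$,
acting faithfully on a model of $X$, such that every deformation of the
identity is of the form $g(t,x) = \alpha(t) \cdot x$ for a unique rational map
$\alpha : T \rat A$. Moreover, $a(b \cdot x) = a(x) + \tau(b)$ for a
homomorphism $\tau : A \to \Alb(X)$ with finite kernel.
\end{proposition}

\begin{proof}
Fix an algebraically closed extension $\Omega$ of $k$, of infinite
transcendence degree. For $f \in \Bir(X_{\Omega})$, let $k(f) \subset \Omega$
be the smallest field of definition of its graph, and $\dim(f)$ the
transcendence degree of $k(f)$. A \emph{copy} of $f$ is its conjugate under a
$k$-embedding $k(f) \to \Omega$; the copy determines the embedding. We say
that several elements are \emph{independent} if their fields of definition
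are algebraically independent over $k$. As $k$ is algebraically closed,
these fields are then linearly disjoint.

Let $\Gamma \subset \Bir(X_{\Omega})$ consist of the generic members of all
deformations of the identity, for all embeddings $k(T) \to \Omega$. By
Proposition \ref{prop:deg}, this makes sense and $\Gamma$ is stable under
inverses. It is also stable under copies, and under products of two
independent elements, since two deformations can be composed over the product
of their bases.

We first show that \emph{$\dim(f)$ is bounded on $\Gamma$}. For a deformation
$g$, we have $a(g(t,x)) = a_1(t) + a_2(x)$, and setting $t = 0$ shows that
$a_2 - a$ is constant. Thus, every $f \in \Gamma$ satisfies
$a \circ f = a + \tau(f)$ for a point $\tau(f) \in \Alb(X)(k(f))$. We claim
that $k(f)$ is algebraic over $k(\tau(f))$. Otherwise, there is an
algebraically closed field $k'$ with $k(\tau(f)) \subset k' \subset \Omega$,
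such that $k' k(f)$ is the function field of a curve over $k'$. By
Proposition \ref{prop:alb} over $k'$, the map $f$ is defined over $k'$, a
contradiction. The claim yields $\dim(f) \leq \dim \Alb(X)$.

Next, we \emph{construct $A$}. Let $d$ be the maximum of $\dim$ on $\Gamma$,
and $u,v,w$ independent copies of an element where it is attained. Then
\[ s := uv^{-1}, \quad s' := vw^{-1}, \quad ss' = uw^{-1} \]
lie in $\Gamma$ and are copies of one another. As $k(s,s',v) = k(u,v,w)$ has
transcendence degree $3d$, we see that $\dim(s) = d$ and that $s$, $s'$ are
independent. Also, any two of $s$, $s'$, $ss'$ generate the same field.
So composition defines a birational group law on a model of $k(s)$, and $s$
defines a birational action on $X$. By Weil's regularization theorem (see
\cite{Weil}), these come from a smooth connected algebraic group $A$ with
function field $k(s)$, acting on a model of $X$ so that its generic point
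acts as $s$. The action is faithful, since $s$ is defined over no proper
subfield of $k(A)$. The map $\tau$ is a homomorphism $A \to \Alb(X)$, with
finite kernel by the claim. Hence $A$ is an abelian variety.

Finally, we check the \emph{universal property}. Let $f$ be the generic member
of a deformation $g$. Choose a generic point $s$ of $A$ independent of $f$,
and set $h := fs \in \Gamma$. Since $k(f,h) = k(f,s)$ and $\dim(h) \leq d$, the
elements $f$, $h$ are independent. So $k(f,h)$ is the function field of a
product of models of $k(f)$ and $k(h)$. In the equality $f = hs^{-1}$, where
$s \in A(k(f,h))$, we may thus specialize $h$ to a general $k$-point. This
yields
\[ g(t,x) = c(\beta(t) \cdot x) \]
for some $c \in \Bir(X)$ and $\beta : T \rat A$. Pull this back to the
normalization of a curve through $0$ and a general point of $T$. There
$\beta$ extends to a morphism; let $b_0$ be its value at a point over $0$.
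Then $c(b_0 \cdot x) = x$, and hence $\alpha := \beta - b_0$ has the required
property. It is unique by faithfulness.
\end{proof}

By the universal property, every birational action of an abelian variety on
$X$ factors through a homomorphism to $A(X)$. In particular, a birational map
$X \rat X'$ is equivariant for a unique isomorphism $A(X) \cong A(X')$, and
$A(B) = B$ for any abelian variety $B$. For an arbitrary variety $X$, we set
$A(X) := A(N(X))$.

\begin{lemma}\label{lem:prod}
We have $A(X \times Z) = A(X) \times A(Z)$ for all varieties $X$, $Z$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:N}, we may assume that $X$, $Z$ are smooth and non-uniruled.
Let $B := A(X \times Z)$. The $X$-component of $b \cdot (x,z)$ is a
deformation of the identity of $X$ over $B \times Z$, with base point
$(0,z_0)$ for a general $z_0$. So it equals
$(\alpha_1(b) + \alpha_2(z)) \cdot x$, where $\alpha_1$, $\alpha_2$ are
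morphisms to $A(X)$ and $\alpha_1(0) = 0$. Setting $b = 0$ gives
$\alpha_2 = 0$. The same holds for the $Z$-component; thus, $B$ acts through
a homomorphism to $A(X) \times A(Z)$. The universal property of $B$ provides
its inverse.
\end{proof}

Let $X$ be non-uniruled, and denote by $I_X \subset k(X)$ the field of
invariants of $A(X)$. The extension $k(X)/I_X$ is regular, since $A(X)$ is
smooth and connected. By Rosenlicht's theorem (see \cite{Rosenlicht}), we may
replace $X$ with a smooth model on which $A(X)$ acts, and which has a smooth
surjective morphism
\[ q_X : X \longrightarrow Q(X) \]
whose fibers are the orbits, where $k(Q(X)) = I_X$. \emph{From now on,
non-uniruled varieties are represented by such models whenever $q_X$ is
used.} Every orbit is isomorphic to a quotient abelian variety of $A(X)$.
We set
\[ d(X) := \dim Q(X). \]
By Lemma \ref{lem:prod}, we have $Q(X \times Z) \sim Q(X) \times Q(Z)$. Hence
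$d$ is additive on products, and the birational class of $Q(X)$ depends only
on the class of $X$ under $\approx$. Also, $d(X) = 0$ if and only if $X$ is
birational to an abelian variety.

\subsection{Prime varieties}
\label{subsec:prime}

Given a non-uniruled variety $Z$, we say that an abelian variety is \emph{of
type $Z$} if all its simple factors are isogenous to factors of $A(Z)$.

\begin{lemma}\label{lem:exist}
Let $Z$ be a non-uniruled variety. Then
\[ Z \times B \sim Z_1 \times \cdots \times Z_r \times B', \]
where the $Z_i$ are prime, and $B$, $B'$ and the $A(Z_i)$ are abelian varieties
of type $Z$. If $A(Z) = 0$, then $Z$ is prime if and only if it is
indecomposable.
\end{lemma}

\begin{proof}
We argue by induction on $d(Z)$. The first assertion is clear if $d(Z) = 0$ or
$Z$ is prime. Otherwise, $Z \times B \sim Y_1 \times Y_2$ for an abelian variety
$B$ and varieties $Y_i$ with $d(Y_i) > 0$.

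For any abelian variety $C$, denote by $C^*$ the sum of its simple abelian
subvarieties which are not of type $Z$. The isomorphism
$A(Z) \times B \cong A(Y_1) \times A(Y_2)$ sends $B^*$ onto
$A(Y_1)^* \times A(Y_2)^*$. Taking fields of invariants, we obtain
\[ Z \times B/B^* \sim Y'_1 \times Y'_2, \quad \text{where} \quad
k(Y'_i) = k(Y_i)^{A(Y_i)^*}. \]
Thus, the $Y'_i$ are non-uniruled, and $B/B^*$ and the $A(Y'_i)$ are of type
$Z$. Since $A(Y_i)$ acts birationally on $Y'_i$ with field of invariants
$I_{Y_i}$, we have $d(Y'_i) \leq d(Y_i) < d(Z)$. So the induction hypothesis
applies to $Y'_1$ and $Y'_2$, which proves the first assertion.

If $A(Z) = 0$, then $B = B' = 0$ in that assertion; hence $Z$ is prime if it is
indecomposable. The converse holds because $Z$ has no non-zero abelian variety
as a birational direct factor.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

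\subsection{The exchange property}
\label{subsec:exch}

Consider non-uniruled varieties $X$, $Z$, $Y$, $W$ and a birational map
\[ X \times Z \rat Y \times W, \]
by which we identify the two function fields. This map is equivariant for
\[ A := A(X) \times A(Z) = A(Y) \times A(W). \]
So the largest open $P \subset X \times Z$ on which it is an open immersion is
$A$-stable. We view $P$ as an open of both products. The morphisms $q_X$,
$q_Z$, $q_Y$, $q_W$ are then defined on $P$ and invariant under $A$.

\begin{lemma}\label{lem:rect}
Let $F \subset P$ be a non-empty fiber of $q_X$ or $q_Z$ over a $k$-point. The
closure of $F$ in $Y \times W$ is a product $R \times S$, where $R \subset Y$
is an $A(Y)$-stable subvariety and $S \subset W$ is an $A(W)$-stable subvariety.
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat $q_Z$. For $u,v \in P$, denote by
$u * v \in Y \times W$ the point having the $Y$-component of $u$ and the
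$W$-component of $v$. Since $u * u = u$, the rational map
\[ (X \times X) \times Z \rat Z, \quad
(x,x',z) \longmapsto \pr_Z((x,z) * (x',z)) \]
is a deformation of the identity of $Z$, based at a general point of the
diagonal. By Proposition \ref{prop:A}, it preserves $q_Z$. This means that
\begin{equation}\label{eq:star}
q_Z(u * v) = q_Z(u)
\end{equation}
whenever $u$, $v$, $u * v$ lie in $P$ and $\pr_Z(u) = \pr_Z(v)$.

Now let $u,v \in F(k)$ be such that $u * v \in P$. Choose $b \in A(Z)(k)$ with
$\pr_Z(b \cdot v) = \pr_Z(u)$, and write $b = (b_1,b_2) \in A(Y) \times A(W)$.
Then $u * (b \cdot v) = (0,b_2) \cdot (u * v)$ lies in $P$. Applying
(\ref{eq:star}) to $u$ and $b \cdot v$, and using the invariance of $q_Z$, we
obtain $u * v \in F$.

The fiber $F$ is irreducible, being open in the product of $X$ with an orbit.
The pairs $(u,v)$ considered above form an open of $F \times F$ which contains
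the diagonal, and hence is dense. So the corresponding points $u * v$ are dense
in $R \times S$, where $R$, $S$ are the closures of the projections of $F$.
These closures are stable under $A(Y)$ and $A(W)$ respectively, since $F$ is
$A$-stable.
\end{proof}

The following result is the main step towards Theorems \ref{thm:cancel} and
\ref{thm:factor}.

\begin{proposition}\label{prop:exch}
Assume that $Z$ is prime. After exchanging $Y$ and $W$ if necessary, we have
\[ I_W \subset I_X \quad \text{and} \quad I_Z \subset I_Y. \]
\end{proposition}

\begin{proof}
Let $F$ be a non-empty fiber of $q_X$, with closure $R \times S$. It is open in
$O \times Z$ for an orbit $O \subset X$. Hence $R$, $S$ are non-uniruled and
$Z \approx R \times S$; in particular, $d(R) + d(S) = d(Z)$. As all $A$-orbits
in $P$ have the same dimension, we also have
\[ \dim q_Y(R) + \dim q_W(S) = d(Z). \]
Since $A(Y)$ acts on $R$ through $A(R)$, we have $d(R) \leq \dim q_Y(R)$, and
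likewise for $S$. So both inequalities are equalities. As $Z$ is prime, it
follows that $q_Y$ or $q_W$ is constant on $F$.

We may thus assume that $q_W$ is constant on the fibers of $q_X$ over a dense
subset of $Q(X)$. Then $I_W$ is algebraic over $I_X$. The latter field is
algebraically closed in $k(P)$, and hence $I_W \subset I_X$.

Next, let $F$ be a non-empty fiber of $q_Z$, with closure $R \times S$. It
dominates $Q(X)$, and hence $Q(W)$. Since $S$ is $A(W)$-stable, this forces
$S = W$. As $F$ is closed in $P$, we see that $q_Z$ is constant on
$P \cap (\{y\} \times W)$ for every $y \in Y(k)$. Thus, $I_Z \subset k(Y)$. Since
$I_Z$ consists of $A$-invariants, we conclude that $I_Z \subset I_Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cancel}}
\label{subsec:cancel}

We begin by cancelling a single prime.

\begin{proposition}\label{prop:one}
Let $X$, $Y$ be arbitrary varieties and $Z$ a prime variety. If
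$X \times Z \sim Y \times Z$, then $X \times B \sim Y \times B'$ for some abelian
varieties $B$, $B'$ of type $Z$.
\end{proposition}

\begin{proof}
Denote by $Z'$ the second copy of $Z$, and identify
$L := k(X \times Z) = k(Y \times Z')$. By Lemma \ref{lem:N}, we have
$k(N(X) \times Z) = k(N(Y) \times Z')$ inside $L$. Proposition \ref{prop:exch}
shows that $I_Z$ is contained in $I_{Z'}$ or in $k(Y)$. Likewise, $I_{Z'}$ is
contained in $I_Z$ or in $k(X)$.

If one of $I_Z$, $I_{Z'}$ contains the other, then they are equal, since they are
algebraically closed in $L$ and have the same transcendence degree. Taking
general fibers over $Q(Z)$, we obtain $X \times O \sim Y \times O'$ for two
orbits $O, O' \subset Z$, as desired.

Otherwise, $I_Z \subset k(Y)$ and $I_{Z'} \subset k(X)$. These extensions are
regular, since $L$ is regular over $I_Z$ and over $I_{Z'}$. Let $(q,q')$ be a
general point of $Q(Z) \times Q(Z')$. Denote by $Y_q$, $X_{q'}$ the fibers of
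$Y \rat Q(Z)$, $X \rat Q(Z')$, and by $O \subset Z$, $O' \subset Z'$ the orbits
over $q$, $q'$. Taking fibers of our birational map over $q$, over $q'$, and over
$(q,q')$ yields
\[ X \times O \sim Y_q \times Z, \quad
X_{q'} \times Z \sim Y \times O', \quad
X_{q'} \times O \sim Y_q \times O'. \]
Therefore,
\[ X \times O \times O' \sim Y_q \times O' \times Z
\sim X_{q'} \times O \times Z \sim Y \times O \times O'. \qedhere \]
\end{proof}

We now prove the theorem. We may assume that \emph{$Z$ is non-uniruled}.
Indeed, if $X$ is non-uniruled, then $X \times N(Z) \sim N(Y) \times N(Z)$ by
Lemma \ref{lem:N}. So $\dim N(Y) = \dim(X) = \dim(Y)$, and hence $Y$ is
non-uniruled. We may then replace $Z$ with $N(Z)$, which does not change $A(Z)$.

Multiplying both sides by an abelian variety of type $Z$, we may decompose $Z$ as
in Lemma \ref{lem:exist}. We then remove the prime factors one at a time, by
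Proposition \ref{prop:one}. The outcome is a birational map
\begin{equation}\label{eq:B}
X \times B \rat Y \times B',
\end{equation}
where $B$, $B'$ are of type $Z$. By Lemma \ref{lem:prod}, we have
\begin{equation}\label{eq:A}
A(X) \times B \cong A(Y) \times B', \quad
A(X) \times A(Z) \cong A(Y) \times A(Z).
\end{equation}
Hence $B \times A(X) \times A(Z) \cong B' \times A(X) \times A(Z)$. So (i) follows
by multiplying (\ref{eq:B}) with $A(X) \times A(Z)$.

Assume in addition that $\Hom(A(X),A(Z)) = 0$. By (\ref{eq:A}), $A(Y)$ is isogenous
to $A(X)$; so neither has a simple factor of type $Z$. The first isomorphism in
(\ref{eq:A}), which is induced by (\ref{eq:B}), thus restricts to an isomorphism
$\theta : B \to B'$. Let $\pi : X \times B \rat B'$ be the second component of
(\ref{eq:B}). It factors through the equivariant birational map
$N(X) \times B \rat N(Y) \times B'$, and hence
\[ \pi(x,b) = \pi(x,0) + \theta(b). \]
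It follows that $(\pr_X,\pi) : X \times B \rat X \times B'$ is birational. So a
general fiber of $\pi$ is birational to $X$, as well as to $Y$. This proves (ii).

\begin{remark}\label{rem:sharp}
Let $V$ be the threefold of \cite{BCSS}. Then
$V \times \bP^3 \sim \bP^3 \times \bP^3$ and $A(V) = 0$, but $V \not\sim \bP^3$. By
Theorem \ref{thm:cancel} (ii), there is no abelian variety $B$ such that
$V \times B \sim \bP^3 \times B$. Thus, neither assertion of the theorem extends to
the case where $X$ and $Z$ are both uniruled.
\end{remark}

\subsection{Proof of Theorem \ref{thm:crit}}
\label{subsec:crit}

If $Z$ is non-uniruled and $A(Z) = 0$, then $Z$ is cancellable by Theorem
\ref{thm:cancel} (ii). The converse is a special case of the next proposition. The
twisting construction in its proof is an analogue of Charlap's examples of
non-cancellation for flat manifolds (see \cite{Charlap}).

\begin{proposition}\label{prop:non}
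Let $Z$ be a variety with a faithful action of a non-zero abelian variety $A$.
Then there are smooth projective non-uniruled varieties $X \not\sim Y$ such that
$X \times Z \sim Y \times Z$.
\end{proposition}

\begin{proof}
By \cite[Thm.~1]{Brion}, the smooth locus of $Z$ is covered by $A$-stable
quasi-projective opens; we replace $Z$ with one of them. Then $A$ acts on
$\Alb(Z)$ by translations, through a homomorphism $\tau$ with finite kernel. This
is the Nishi--Matsumura theorem, in the form of \cite[Cor.~4]{Brion}. By Poincar\'e
reducibility, there is a homomorphism $\rho : \Alb(Z) \to A$ such that
$\rho \circ \tau$ is the multiplication by some $n \geq 1$. Then
$\psi := \rho \circ a$ satisfies
\begin{equation}\label{eq:psi}
\psi(b \cdot z) = \psi(z) + nb.
\end{equation}

Let $g := \dim(A)$. Fix a smooth projective curve $D$ of genus $2$, and let $m$ be
the order of $\Aut(D)$. Choose a prime $\ell > 2gm + 1$ which is invertible in $k$
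and does not divide $n$, and a generator $u$ of $\bF_{\ell}^{\times}$. Then
$u^{2gm} \neq 1$. Let $C \to D$ be a Galois cover of smooth projective curves with
group $H := A[\ell] \cong (\bZ/\ell)^{2g}$, such that the inertia groups generate
$H$. (To obtain it, choose $2g$ distinct points $p_i \in D$, and adjoin the
$\ell$th roots of functions $f_1,\ldots,f_{2g}$ such that $f_j$ has order
$\delta_{ij}$ at $p_i$.) For $e \in \bF_{\ell}^{\times}$, set
\[ X_e := (C \times A)/H, \quad \text{where} \quad
h \cdot (c,b) = (h \cdot c, b + eh). \]
This variety is smooth and projective, as $H$ acts freely. It is finite over
$D \times A/H$, and hence non-uniruled.

We first show that \emph{$X_1 \times Z \sim X_u \times Z$}. The group $A \times A$
acts on $A \times Z$ factorwise. By (\ref{eq:psi}), the automorphisms
\[ (b,z) \longmapsto (b + \psi(z), z), \quad (b,z) \longmapsto (b, b \cdot z) \]
of $A \times Z$ are equivariant relative to the automorphisms of $A \times A$ with
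matrices
\[ \begin{pmatrix} 1 & n \\ 0 & 1 \end{pmatrix}, \quad
\begin{pmatrix} 1 & 0 \\ 1 & 1 \end{pmatrix}. \]
Modulo $\ell$, these matrices generate ${\rm SL}_2(\bF_{\ell})$, which contains
${\rm diag}(u,u^{-1})$. So some automorphism $\Phi$ of $A \times Z$ conjugates the
action of $(h,0)$ into that of $(uh,0)$, for all $h \in H$. Then
$\id_C \times \Phi$ descends to an isomorphism $X_1 \times Z \cong X_u \times Z$.

Next, we show that \emph{$X_1 \not\sim X_u$}. Let $K := k(D)$, with absolute Galois
group $\Gal_K$, and let $\chi : \Gal_K \to H$ be the homomorphism defined by $C$.
Denote by $\xi \in H^1(K,A)$ its image. Up to a sign independent of $e$, the generic
fiber of $X_e \to D$ is the $A_K$-torsor with class $e \xi$.

Assume that there is a birational map $X_1 \rat X_u$. As every rational map from $A$
to $D$ is constant, this map lies over an automorphism $\sigma$ of $D$. It induces
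an isomorphism of generic fibers, equivariant relative to an automorphism $\theta$
of the abelian variety $A_K$. Moreover, $\theta$ is defined over $k$, since $k$ is
algebraically closed. Thus, $\theta_*(\xi) = u \, \sigma^*(\xi)$. Iterating $m$
times gives $\theta^m_*(\xi) = u^m \xi$. So the homomorphism
\[ \chi' := (\theta^m - u^m) \circ \chi : \Gal_K \longrightarrow H \]
has trivial image in $H^1(K,A)$. By the Kummer sequence, $\chi'$ is the class of the
pull-back of the \'etale isogeny $\ell : A \to A$ under a point of $A(K)$, that is,
under a morphism $D \to A$. Hence $\chi'$ is unramified. As the inertia groups
generate $H$, it follows that $\theta^m = u^m$ on $H$. But the determinant of
$\theta$ on $H$ is $\deg(\theta) = 1$. So $u^{2gm} = 1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:factor}}
\label{subsec:factor}

The existence of both decompositions is given by Lemma \ref{lem:exist}.

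(i) The classes of non-uniruled varieties under $\approx$ form a commutative monoid,
in which $d$ is additive and vanishes only on the unit. By Proposition
\ref{prop:one}, primes can be cancelled in this monoid. So uniqueness follows by the
usual induction, once we know that a prime $Z$ which divides a product $Y \times W$
divides one of the factors.

Absorbing abelian varieties in the other factors, we may assume that
$X' \times Z \sim Y \times W$ for some $X'$. By Proposition \ref{prop:exch}, we may
also assume that $I_W \subset k(X')$. This extension is regular, as it is contained
in the regular extension $k(Y \times W)/I_W$. Taking fibers over a general point
$q \in Q(W)$ gives $X'_q \times Z \sim Y \times O$, where $O \subset W$ is an orbit.
Thus, $Z$ divides $Y$.

(ii) Consider two decompositions
\[ k(X) = k(Z_1 \times \cdots \times Z_r) = k(W_1 \times \cdots \times W_s) \]
into indecomposables. By Lemmas \ref{lem:prod} and \ref{lem:exist}, all the factors
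are prime, and $I_{Z_i} = k(Z_i)$, $I_{W_j} = k(W_j)$. Fix $i$. For each $j$,
Proposition \ref{prop:exch} shows that $k(Z_i)$ lies in $k(W_j)$ or in
$k(\prod_{l \neq j} W_l)$. The intersection of the latter fields over all $j$ is $k$.
Hence $k(Z_i) \subset k(W_j)$ for some $j$. By symmetry,
$k(W_j) \subset k(Z_{i'})$ for some $i'$. Then $i' = i$, and $k(Z_i) = k(W_j)$.
Exchanging the two decompositions completes the proof.

\subsection{Proofs of Corollaries \ref{cor:fin} and \ref{cor:ring}}
\label{subsec:cor}

We start with Corollary \ref{cor:fin}; let $A := A(X)$. A birational map
$X \rat Y \times W$ yields a subfield $I_W \subset I_X$ and an abelian subvariety
$A(W) \subset A$. This pair determines $Y$ up to birational equivalence: the field of
invariants of $A(W)$ in $k(X)$ is $k(Y \times Q(W))$, and $Y$ is the general fiber
over $Q(W)$. So it suffices to show that there are finitely many such pairs modulo
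$\Bir(X)$.

Write $X \times B \sim Z_1 \times \cdots \times Z_r \times B'$ as in Lemma
\ref{lem:exist}; then $I_X = k(\prod_i Q(Z_i))$. By Proposition \ref{prop:exch},
applied to the decomposition $(Y \times B) \times W$, each $I_{Z_i}$ lies in $I_Y$ or
in $I_W$. Comparing transcendence degrees, we see that $I_W$ is algebraic over the
compositum of the $I_{Z_i}$ that it contains, and hence equal to it. This leaves at
most $2^r$ possibilities for $I_W$.

By the main theorem of \cite{LOZ}, the group $\Aut(A)$ has finitely many orbits on
the set of abelian subvarieties of $A$. Choose $\psi : X \rat A$ and $n$ satisfying
(\ref{eq:psi}). The automorphisms of the form $\theta = 1 + n\beta$, where
$\beta \in \End(A)$, form a subgroup of finite index in $\Aut(A)$. For such a
$\theta$, set
\[ f_{\theta}(x) := \beta(\psi(x)) \cdot x. \]
Using (\ref{eq:psi}), one checks that
$f_{\theta} \circ f_{\theta'} = f_{\theta\theta'}$ and
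$f_{\theta}(b \cdot x) = \theta(b) \cdot f_{\theta}(x)$. Thus, $f_{\theta}$ is a
birational automorphism of $X$ which fixes $I_X$ pointwise and induces $\theta$ on
$A$. This yields the desired finiteness.

We now turn to Corollary \ref{cor:ring}. By a theorem of Larsen and Lunts (see
\cite{LL}), $K_0(\Var_k)/(\bL)$ is the monoid ring over $\bZ$ of stable birational
classes, a smooth projective variety being sent to its own class. So $[Z]$ is a zero
divisor if and only if multiplication by $Z$ is not injective on that monoid. If
$A(Z) = 0$ and $X \times \bP^i \times Z \sim Y \times \bP^j \times Z$, then
$X \times \bP^i \sim Y \times \bP^j$ by Theorem \ref{thm:crit}; this is the required
injectivity. By Lemma \ref{lem:N}, stably birational non-uniruled varieties are
birational. Hence injectivity fails when $A(Z) \neq 0$, by Proposition
\ref{prop:non}. For the same reason, Theorem \ref{thm:factor} (i) shows that distinct
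monomials in pairwise inequivalent primes have distinct stable birational classes.
They are therefore linearly independent over $\bZ$.

\begin{thebibliography}{99}

\bibitem{Abhyankar}
S.~Abhyankar, \emph{On the valuations centered in a local domain},
Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem{BCSS}
A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, P.~Swinnerton-Dyer,
\emph{Vari\'et\'es stablement rationnelles non rationnelles},
Ann. of Math. \textbf{121} (1985), 283--318.

\bibitem{BY}
A.~Belov, J.-T.~Yu, \emph{On low-dimensional cancellation problems},
preprint, 2005.

\bibitem{BHPS}
B.~Bhatt, W.~Ho, Zs.~Patakfalvi, C.~Schnell,
\emph{Moduli of products of stable varieties},
Compos. Math. \textbf{149} (2013), 2036--2070.

\bibitem{Brion}
M.~Brion, \emph{Algebraic group actions on normal varieties}, arXiv:1703.09506.

\bibitem{Charlap}
L.~Charlap, \emph{Compact flat Riemannian manifolds. I},
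Ann. of Math. \textbf{81} (1965), 15--30.

\bibitem{Deveney}
J.~K.~Deveney, \emph{The cancellation problem for function fields},
Proc. Amer. Math. Soc. \textbf{103} (1988), 363--364.

\bibitem{Druel}
S.~Druel, \emph{A decomposition theorem for singular spaces with trivial
canonical class of dimension at most five}, arXiv:1606.09006.

\bibitem{Fujita}
T.~Fujita, \emph{Cancellation problem of complete varieties},
Invent. Math. \textbf{64} (1981), 119--121.

\bibitem{Hanamura}
M.~Hanamura, \emph{Structure of birational automorphism groups, I:
non-uniruled varieties}, Invent. Math. \textbf{93} (1988), 383--403.

\bibitem{HM}
H.~Hauser, G.~M\"uller, \emph{The cancellation property for direct products of
analytic space germs}, Math. Ann. \textbf{286} (1990), 209--223.

\bibitem{Horst}
C.~Horst, \emph{Decomposition of compact complex varieties and the cancellation
problem}, Math. Ann. \textbf{271} (1985), 467--477.

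\bibitem{Kang}
M.-c.~Kang, \emph{A note on the birational cancellation problem},
J. Pure Appl. Algebra \textbf{77} (1992), 141--154.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KL}
J.~Koll\'ar, M.~Larsen, \emph{Quotients of Calabi--Yau varieties},
Progr. Math. \textbf{270}, Birkh\"auser, 2009, 179--211.

\bibitem{Lang}
S.~Lang, \emph{Abelian varieties}, Interscience, 1959.

\bibitem{LL}
M.~Larsen, V.~Lunts, \emph{Motivic measures and stable birational geometry},
Mosc. Math. J. \textbf{3} (2003), 85--95.

\bibitem{LOZ}
H.~W.~Lenstra, F.~Oort, Yu.~G.~Zarhin, \emph{Abelian subvarieties},
J. Algebra \textbf{180} (1996), 513--516.

\bibitem{LS}
H.-Y.~Lin, E.~Shinder, \emph{Motivic invariants of birational maps},
arXiv:2207.07389.

\bibitem{LiuS}
Q.~Liu, J.~Sebag, \emph{The Grothendieck ring of varieties and piecewise
isomorphisms}, Math. Z. \textbf{265} (2010), 321--342.

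\bibitem{MM}
T.~Matsusaka, D.~Mumford, \emph{Two fundamental theorems on deformations of
polarized varieties}, Amer. J. Math. \textbf{86} (1964), 668--684.

\bibitem{Nagata}
M.~Nagata, \emph{A theorem on valuation rings and its applications},
Nagoya Math. J. \textbf{29} (1967), 85--91.

\bibitem{Naumann}
N.~Naumann, \emph{Algebraic independence in the Grothendieck ring of varieties},
Trans. Amer. Math. Soc. \textbf{359} (2007), 1653--1683.

\bibitem{Poonen}
B.~Poonen, \emph{The Grothendieck ring of varieties is not a domain},
Math. Res. Lett. \textbf{9} (2002), 493--497.

\bibitem{Rosenlicht}
M.~Rosenlicht, \emph{A remark on quotient spaces},
An. Acad. Brasil. Ci. \textbf{35} (1963), 487--489.

\bibitem{Shioda}
T.~Shioda, \emph{Some remarks on abelian varieties},
J. Fac. Sci. Univ. Tokyo Sect. IA \textbf{24} (1977), 11--21.

\bibitem{Weil}
A.~Weil, \emph{On algebraic groups of transformations},
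Amer. J. Math. \textbf{77} (1955), 355--391.

\end{thebibliography}

\end{document}
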